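# The scaling limit of Hamiltonian lattice φ⁴ theory in 2+1 dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Hamiltonian lattice φ⁴ theory on the two-dimensional torus has a continuum limit for every coupling and mass. The Hamiltonians converge in the norm resolvent sense, at a polynomial rate in the lattice spacing. The time-zero fields and momenta converge to an irreducible non-Fock representation of the canonical commutation relations. The real-time dynamics converges, and the limit is causal with speed of light one. In particular, the wavelet renormalization group of Stottmeister, Morinelli, Morsella and Tanimoto converges for an interacting quantum field theory.

## 1. Results

Let $\mathbb T^2=(\mathbb R/\mathbb Z)^2$, $\varepsilon=2^{-N}$ and $\Lambda_N=(\varepsilon\mathbb Z/\mathbb Z)^2$. On $\Lambda_N$ write $\int f=\varepsilon^2\sum_xf(x)$, and let $\partial$ be the forward difference gradient. Momenta lie in $2\pi\mathbb Z^2\cap[-\pi/\varepsilon,\pi/\varepsilon)^2$ and are added modulo $2\pi/\varepsilon$. Put
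$$|\hat k|^2=\sum_j4\varepsilon^{-2}\sin^2(\varepsilon k_j/2),\qquad \gamma_k=(1+|\hat k|^2)^{1/2}.$$

Fix $\lambda>0$ and $m^2\in\mathbb R$. On $\mathcal H_N=L^2(\mathbb R^{\Lambda_N})$, with $[\phi(x),\pi(y)]=i\varepsilon^{-2}\delta_{xy}$, define
$$H_N=\int\Big(\tfrac12\pi^2+\tfrac12|\partial\phi|^2+\tfrac12m_N^2\phi^2+\tfrac\lambda4\phi^4\Big)-\text{const},$$
$$m_N^2=m^2-\frac{3\lambda}2\sum_q\frac1{\gamma_q}+\frac{9\lambda^2}2\sum_{q,r}\frac1{\gamma_q\gamma_r(\gamma_q+\gamma_r+\gamma_{q+r})^2}.$$
These are the usual one- and two-loop counterterms. The constant gives the ground state $\Omega_N$ energy zero.

For a pair $z=(f,g)$ of real functions, let $W_N(z)=e^{i\int(f\phi+g\pi)}$. Lattice functions are compared with functions on $\mathbb T^2$ by extending their Fourier coefficients by zero.

**Theorem 1.** Let $s>1/2$. There are a Hilbert space $\mathcal H$, a self-adjoint operator $H\ge0$, unitaries $W(z)$ for $z\in H^s(\mathbb T^2;\mathbb R^2)$, isometries $I_N:\mathcal H\to\mathcal H_N$ for large $N$, and constants $C,\kappa>0$ with the following properties.

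**(a) Hamiltonians and dynamics.** $H$ has compact resolvent, $\ker H=\mathbb C\Omega$, and
$$\|(H_N+1)^{-1}-I_N(H+1)^{-1}I_N^*\|+\|\Omega_N-I_N\Omega\|\le C\varepsilon^\kappa,$$
$$\|(e^{itH_N}I_N-I_Ne^{itH})(H+1)^{-2}\|\le C(1+|t|)\varepsilon^\kappa .$$
In particular, every eigenvalue converges at rate $\varepsilon^\kappa$.

**(b) Canonical fields.** $W$ is a strongly continuous irreducible representation of the Weyl relations. If $z$ has only frequencies $|k|\le\varepsilon^{-1/14}$, then $W_N(z)I_N=I_NW(z)$. If $z_N\to z$ in $H^s$, then $W_N(z_N)I_N-I_NW(z)\to0$ strongly.

**(c) Translations.** The translations of $\mathbb T^2$ are implemented by a strongly continuous unitary group that fixes $\Omega$ and commutes with $H$.

**(d) Causality.** $e^{itH}W(z)e^{-itH}$ commutes with $W(z')$ whenever $\operatorname{dist}(\operatorname{supp}z,\operatorname{supp}z')>|t|$.

**(e) Interaction.** The law of $\phi$ in $\Omega$ is not absolutely continuous with respect to any translation-invariant Gaussian law. So $\Omega$ is not quasi-free, and $W$ is inequivalent to the Fock representation of every mass.

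Let $\mathsf s$ be the tensor square of a Daubechies scaling function, D4 or smoother, with filter $(h_j)$. The scaling maps $\alpha^n_N$ of [1] are the compositions of
$$\phi(x)\mapsto\tfrac12\sum_jh_j\,\phi(x+2^{-n-1}j),\qquad x\in\Lambda_n,$$
and likewise for $\pi$. The map $\alpha^n_\infty$ sends $\phi(x)$ and $\pi(x)$ to the continuum fields smeared with the periodization of $4^n\mathsf s(2^n(\cdot-x))$.

**Corollary 2.** For $A_1,\dots,A_r$ in the Weyl algebra of $\Lambda_n$ and $t_1,\dots,t_r\in\mathbb R$,
$$\lim_{N\to\infty}\Big\langle\Omega_N,\prod_je^{it_jH_N}\alpha^n_N(A_j)e^{-it_jH_N}\,\Omega_N\Big\rangle=\Big\langle\Omega,\prod_je^{it_jH}\alpha^n_\infty(A_j)e^{-it_jH}\,\Omega\Big\rangle .$$
The scaling limit state on the inductive limit algebra is pure and not quasi-free.

### Previous results

The wavelet scheme was carried out for the free field in [1, 2] and for free fermions in [3]. The outlook of [1] asks for interacting models, already in one space dimension, and for error bounds. The Lieb–Robinson argument in [1] gives only a speed $c'>1$.

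For φ⁴ in 2+1 dimensions, the best previous results are the following.

- Glimm [4] constructed the renormalized Hamiltonian as a symmetric operator on a non-Fock space. Weyl representations on that space are studied in [5], and semiboundedness is proved in [6].
- Euclidean methods give the Wightman theory at weak coupling [7] and convergence of Euclidean lattice measures [8].
- Barashkov and Gunaratnam [9] construct from Euclidean amplitudes a self-adjoint Hamiltonian on $\mathbb T^2$ with discrete spectrum and a simple ground state. They leave open whether the cutoff ground states converge to that ground state.

Lieb–Robinson bounds for lattice φ⁴ were recently obtained at fixed lattice spacing [10, 11]. The quantum algorithm of [12] uses the Hamiltonians $H_N$ and estimates the lattice error by effective field theory.

To our knowledge, the following are new: the convergence of the Hamiltonians, ground states and real-time dynamics, the rates, and the irreducibility and causality of the resulting canonical fields. We work in finite volume. We do not prove Lorentz covariance or identify $H$ with the operator of [9].

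### Method

We compare consecutive lattices. Each comparison gains a power of $\varepsilon$, so the a priori estimates may lose any power of $N=\log_2(1/\varepsilon)$. With that allowance, the stability bound has a short proof, and the first-order dressed vacuum is log-concave in all but very low modes. The high modes can then be eliminated by a Poincaré inequality.

The dressing goes back to Friedrichs and Glimm [4]. Section 4 follows the variational method of Barashkov and Gubinelli [13]. Section 3 is a Born–Oppenheimer version of the two-scale argument of [14]. Section 7 adapts [15].

## 2. The dressed Hamiltonian

In Sections 2–5, $N$ is large and fixed. A statement without an index holds on either lattice $\Lambda\in\{\Lambda_N,\Lambda_{N+1}\}$. The index $i\in\{0,1\}$ refers to $\Lambda_{N+i}$. Constants $C,c$ do not depend on $N$. Set
$$\delta=\varepsilon^{1/28},\quad K_1=\delta^{-2},\quad K_2=\delta^{-6},\quad K_3=\delta^{-14}=\varepsilon^{-1/2}.$$

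Since $\gamma_k\asymp1+|k|$, we have $\sum\gamma_k^{-2}\le CN$, $\sum_{|k|\le K}\gamma_k^{-1}\le CK$ and $\sum_{|k|>K}\gamma_k^{-3}\le C/K$. The AM–GM and Young inequalities give
$$\sup_k\sum_{p+q+r=k}\frac1{\gamma_p\gamma_q\gamma_r(\gamma_p+\gamma_q+\gamma_r)}\le\|\gamma^{-4/3}\|_{\ell^{3/2}}^3\le CN^2.\tag{1}$$

Choose $M=C_0N$ with $C_0\ge1$ such that $M\ge3\lambda\sum\gamma_k^{-2}$ on both lattices. Define
$$\omega_k^2=M^2+|k|^2\quad(|k|\le K_3),\qquad\omega_k^2=M^2+|\hat k|^2\quad(|k|>K_3).$$
Then $0\le\omega^2-\gamma^2\le M^2$.

Let $\mu$ be the Gaussian law of $\phi=\sum\phi_ke^{ikx}$ with covariance $(2\omega)^{-1}$. Dividing wave functions by the square root of its density identifies the Hilbert space with $L^2(\mu)$. We write $\|\cdot\|_p$ for the $L^p(\mu)$ norm. On field space $L^2(\Lambda)$, $\nabla$ denotes the gradient and $|\cdot|$ the norm.

Let $\mathsf L$ be the Ornstein–Uhlenbeck operator with form $\frac12\int|\nabla u|^2d\mu$. Write $[k_1,\dots,k_n]=\omega_{k_1}+\dots+\omega_{k_n}$, and put
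$$V=\frac\lambda4\int{:}\phi^4{:}\,,\qquad F=\mathsf L^{-1}V=\frac\lambda4\sum_{k_1+\dots+k_4=0}\frac{{:}\phi_{k_1}\cdots\phi_{k_4}{:}}{[k_1,\dots,k_4]},\qquad e_2=\tfrac12\mu(|\nabla F|^2).$$
Up to an additive constant, the lattice Hamiltonian is
$$\mathsf H=\mathsf L+V+\tfrac12\sum_ka_k\,{:}\phi_k\phi_{-k}{:}+e_2,\qquad a_k=|\hat k|^2-\omega_k^2+m_N^2+\frac{3\lambda}2\sum_q\frac1{\omega_q}.$$
We have $|a_k|\le CN^2$. The identity $\int V|u|^2d\mu=\frac12\int\nabla F\cdot\nabla|u|^2d\mu$ gives
$$\langle u,\mathsf Hu\rangle=\mathcal E(u)+\int U|u|^2d\mu,\qquad\mathcal E(u)=\tfrac12\int|\nabla u+u\nabla F|^2d\mu,\tag{2}$$
where
$$U=\tfrac12\sum_ka_k\,{:}\phi_k\phi_{-k}{:}-\tfrac12|\nabla F|^2+e_2 .$$
If $\mathcal E(u)<\infty$ and $|u|^2\mu$ has all moments, then $u$ lies in the form domain and (2) holds.

**Notation.** Write $G\prec\sigma$ if $\|G\|_p\le(pN)^C\sigma$ for all $p\ge2$. We use three rules.

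- **(R1)** A polynomial $P$ of bounded degree, scalar or Hilbert-valued, satisfies $P\prec\|P\|_2$. This is hypercontractivity.
- **(R2)** The relation respects sums, integrals, products and maxima over $2^{CN}$ variables. For maxima, pass to the exponent $pN$.
- **(R3)** If $G$ is scalar and $|\nabla G|\prec\sigma$, then $G-\mu(G)\prec\sigma$.

Rule (R3) follows from Pisier's inequality [16]: for Hilbert-valued $G$ and an independent copy $\tilde\phi$ of $\phi$,
$$\|G-\mu(G)\|_p\le\tfrac\pi2\|\nabla_{\tilde\phi}G(\phi)\|_p.\tag{3}$$

Let $P^{\le K}$ be the conditional expectation of $P$ given the modes $|k|\le K$, and let $P^{>K}=P-P^{\le K}$. Let $\nabla_{\le K}$ be the gradient in those modes. The two lattices share the modes $|k|\le K_3$, with the same law.

**Lemma 3.**

1. $F,U\prec1$.
2. $|\nabla_{\le K}F^{>K'}|+|\nabla_{\le K}U^{>K'}|\prec K/\sqrt{K'}$ for $1\le K\le K'$.
3. $F_0^{\le K_3}=F_1^{\le K_3}$ and $U_0^{\le K_2}-U_1^{\le K_2}\prec\delta$.
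4. $\nabla^2F\ge-\omega/4$ everywhere, and $\|\nabla^2F\|_{\rm op}\prec1$.

*Proof.* If $P=\sum_{k_1+\dots+k_n=0}u(k)\,{:}\phi_{k_1}\cdots\phi_{k_n}{:}$, then
$$\|P\|_2^2\le C\sum|u(k)|^2/(\omega_{k_1}\cdots\omega_{k_n}).\tag{4}$$
For $\nabla_{\le K}P$, one leg is restricted to $|k_j|\le K$ and its factor $1/\omega_{k_j}$ is removed.

By Wick's theorem, $\frac12|\nabla F|^2-e_2$ has the kernels
$$u_6=\frac{\lambda^2}{2[p,k_1,k_2,k_3][p,k_4,k_5,k_6]},\qquad p=k_1+k_2+k_3,$$
$$u_4=\frac{9\lambda^2}4\sum_q\frac1{\omega_q[p,q,k_1,k_2][p,q,k_3,k_4]},\qquad p=q+k_1+k_2,$$
$$u_2(k)=\frac{9\lambda^2}4\sum_{q,r}\frac1{\omega_q\omega_r[k,q,r,k+q+r]^2}.$$

*Parts 1 and 2.* Let
$$S(p)=\sum_{k_1+k_2+k_3=p}\frac1{\omega_{k_1}\omega_{k_2}\omega_{k_3}[p,k_1,k_2,k_3]^2},$$
and let $S'(p)$ be the part with $\max|k_j|>K'$. By (1), $S(p)\le CN^2/\omega_p$ and $S'(p)\le CN^2/K'$. Hence
$$\|F\|_2^2\le C\sum_p\frac{S(p)}{\omega_p}\le CN^3,\qquad\|\nabla_{\le K}F^{>K'}\|_2^2\le C\sum_{|p|\le K}S'(p)\le\frac{CN^2K^2}{K'}.$$

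In $u_4$, one bracket is at least $\frac12[k_1,\dots,k_4]$ and the other is at least $\omega_q$. So $u_4$ is at most $CN$ times the kernel of $F$. The quadratic kernels are bounded by $CN^2$ and do not contribute to part 2.

For $u_6$, the sum in (4) is at most $C\sum_pS(p)^2\le CN^5$. For its gradient, fix the leg $k_1$. Terms in which one of $k_4,k_5,k_6$ exceeds $K'$ contribute at most
$$C\sum_{k_2,k_3}\omega_{k_2}^{-2}\omega_{k_3}^{-2}S'(p)\le CN^4/K'.$$
In the other terms, the sum over $k_4,k_5,k_6$ is at most $S(p)\le CN^2/\omega_p$. They therefore contribute at most $CN^2S'(k_1)$. Now sum over $|k_1|\le K$ and apply (R1).

*Part 3.* The claim for $F$ is immediate. For external momenta at most $K_2$, the kernels $u_6$ agree on the two lattices. So do the summands of $u_4$ and $u_2$ with $|q|,|r|\le K_3/3$. In that range the two dispersions $\gamma$ have relative difference $O(\varepsilon)$. The corresponding parts of $a_k$ therefore differ by $O(1/K_3)$, including the term $|\hat k|^2$.

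It remains to bound the tails on each lattice. The tail of $u_4$ is $O(1/K_3)$, and that of $\sum_q(\omega_q^{-1}-\gamma_q^{-1})$ is $O(N^2/K_3)$. In $\frac12a_k-u_2(k)$, subtract the two double sums term by term. Since $\gamma$ is 1-Lipschitz and $0\le\omega-\gamma\le M\le K_2$, the summands differ by at most
$$\frac{CK_2}{\gamma_q^2\gamma_r^2(\gamma_q+\gamma_r)}.$$
This tail is $O(N^2K_2/K_3)$. By (4),
$$\|U_0^{\le K_2}-U_1^{\le K_2}\|_2\le N^CK_2^{3/2}/K_3\le N^C\delta .$$

*Part 4.* Let $\phi_t=e^{-t\omega}\phi$ and $c_t=\mu(\phi_t(x)^2)$. Then $F=\frac\lambda4\int_0^\infty\!\int{:}\phi_t^4{:}\,dt$, so
$$\nabla^2F(h,h)=3\lambda\int_0^\infty\!\!\int(\phi_t^2-c_t)(e^{-t\omega}h)^2\,dt .$$
Both claims follow from $\int_0^\infty c_t\,dt=\sum_k(2\omega_k)^{-2}$, the choice of $M$, and $\max_x\phi_t(x)^2\prec c_t$. ∎

## 3. Conditioning on low modes

Realize both lattices on one Gaussian space, with the modes $|k|\le K_3$ shared and the others independent. Parts 1 and 4 of Lemma 3 hold for every convex combination of $F_0$ and $F_1$. In this section $F$ is any such combination.

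For $1\le K\le K_3$ write $\phi=(\xi,\zeta)$, where $\xi$ consists of the modes $|k|\le K$. Define
$$e^{-2\bar F(\xi)}=\int e^{-2F}d\mu(\zeta),\qquad\eta_\xi=e^{\bar F(\xi)-F(\xi,\cdot)},\qquad\langle G\rangle_\xi=\int G\,\eta_\xi^2\,d\mu(\zeta).$$
The negative logarithm of the Lebesgue density of $\eta_\xi^2\mu$ has Hessian at least $\omega$. The Brascamp–Lieb inequality [17] gives
$$\operatorname{Var}_\xi G\le\langle|\omega^{-1/2}\nabla_\zeta G|^2\rangle_\xi\le CK^{-1}\langle|\nabla_\zeta G|^2\rangle_\xi.\tag{5}$$

**Lemma 4.**

1. If $G\prec\sigma$, then $\langle|G|\rangle_\xi\prec\sigma$. This also holds when $\xi$ is empty.
2. The derivative of $\xi\mapsto\eta_\xi\in L^2(\mu)$ has operator norm $\Theta(\xi)\prec K^{-1/2}$.
3. If $P$ is a polynomial with $P\prec1$ and $|\nabla_\xi P|\prec\sigma$, then $|\nabla\langle P\rangle_\xi|\prec\sigma+K^{-1/2}$.

*Proof.* *Part 1.* Fix $\xi$ and use the standard Gaussian coordinates $(2\omega)^{1/2}\zeta$, with gradient $D$. Then $D^2F\ge-1/8$. Put $w=\|F(\xi,\cdot)\|_2$. Since $F$ has degree four, $\|DF\|_2\le2w$. So the set $\{|F|\le2w,\ |DF|\le4w\}$ has measure at least $1/2$.

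Let $d$ be the distance to this set. Then $F\ge-2w-4wd-d^2/16$, and $\mu(d>r)\le e^{-r^2/2}$ by Gaussian isoperimetry. Jensen's inequality gives $\int e^{-2F}d\mu(\zeta)\ge e^{-2w}$. Hence $\|\eta_\xi^2\|_2\le e^B$, where $B=\lceil C(1+w^2)\rceil\prec1$. For any $n$,
$$\langle|G|\rangle_\xi\le\langle|G|^B\rangle_\xi^{1/B}\le e\|G(\xi,\cdot)\|_{2B}\le eB^n\sum_{r\ge1}r^{-n}\|G(\xi,\cdot)\|_{2r}.$$
As a function of $\xi$, $\|G(\xi,\cdot)\|_{2r}$ has $L^p$ norm at most $(2rpN)^C\sigma$. Take $n=C+2$.

*Part 2.* We have $\nabla_\xi\eta_\xi=-(\nabla_\xi F-\langle\nabla_\xi F\rangle_\xi)\eta_\xi$. By (5),
$$\Theta^2=\sup_{|h|=1}\operatorname{Var}_\xi(h\cdot\nabla_\xi F)\le CK^{-1}\langle\|\nabla^2F\|_{\rm op}^2\rangle_\xi\prec K^{-1}.$$

*Part 3.* Differentiation gives $|\nabla\langle P\rangle_\xi|\le\langle|\nabla_\xi P|\rangle_\xi+2\Theta\langle P^2\rangle_\xi^{1/2}$. ∎

## 4. The a priori bound

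**Proposition 5.** For every measurable function $G\ge0$ of $\phi$,
$$\operatorname{Tr}(Ge^{-\mathsf H})\le e^{N^C}\|G\|_{16}.$$

*Proof.* We may assume that $\log G$ is bounded.

*Step 1: Feynman–Kac.* Let $X$ be the Gaussian field on $\mathbb M=\mathbb T\times\Lambda$ with covariance $\mathsf C=(-\partial_t^2+\omega^2)^{-1}$. By Hausdorff–Young, its kernel satisfies
$$\|\mathsf C\|_{L^3}^{3/2}\le\sum_{k_0,k}(k_0^2+\omega_k^2)^{-3/2}\le CN.\tag{6}$$

This kernel is the periodization in time of $\mathsf C_\infty=\sum_ke^{-|t|\omega_k+ikx}/2\omega_k$, and $|\mathsf C_\infty|\le Ce^{-|t|}$ for $|t|\ge\frac12$. Therefore
$$e_2=\frac{3\lambda^2}4\int_{\mathbb R\times\Lambda}\mathsf C_\infty^4=\frac{3\lambda^2}4\int_{\mathbb M}\mathsf C^4+O(N^C).$$
Wick ordering with respect to $\mathsf C$ changes $a$ to $a'=a+O(1)$ and adds a constant $O(N^2)$. Also $\operatorname{Tr}e^{-\mathsf L}\le C$. By the Feynman–Kac formula it suffices to prove
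$$-\log\mathbb Ee^{-\Phi(X)}\ge-\frac{3\lambda^2}4\int_{\mathbb M}\mathsf C^4-N^C-\log\|G\|_{16},\tag{7}$$
where
$$\Phi(X)=\frac\lambda4\int_{\mathbb M}{:}X^4{:}+\frac12{:}\langle X,a'X\rangle{:}-\log G(X(0)).$$

*Step 2: the variational formula.* Let $(X_\tau)_{0\le\tau\le1}$ be Brownian motion with covariance $\tau\mathsf C$ and $X_1=X$. Put $\|v\|_{\mathsf C}^2=\langle v,\mathsf C^{-1}v\rangle$. For $\Phi$ bounded below and square integrable, the Boué–Dupuis formula [18, 13] states that
$$-\log\mathbb Ee^{-\Phi(X)}=\inf_v\mathbb E\Big[\Phi(X+Z)+\tfrac12\int_0^1\|v_\tau\|_{\mathsf C}^2d\tau\Big],\qquad Z=\int_0^1v_\tau d\tau,\tag{8}$$
where $v$ is adapted. Fix $v$ with finite cost. Define
$$y_\tau=\lambda\mathsf C\,{:}X_\tau^3{:}\,,\quad l=v+y,\quad Y=\int_0^1y_\tau d\tau,\quad w=Z+Y,\quad\mathcal L=\mathbb E\int_0^1\|l_\tau\|_{\mathsf C}^2d\tau .$$
Then $\mathbb E\|w\|_{\mathsf C}^2\le\mathcal L$. Since ${:}X_\tau^3{:}$ is a martingale, completing the square shows that the cost equals
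$$-\frac{3\lambda^2}4\int_{\mathbb M}\mathsf C^4+\frac{\mathcal L}2+\frac\lambda4\mathbb E\int_{\mathbb M}Z^4+\mathbb E\mathcal R-\mathbb E\log G(X(0)+Z(0)),\tag{9}$$
where
$$\mathcal R=\int_{\mathbb M}\Big(\lambda XZ^3+\tfrac{3\lambda}2{:}X^2{:}\,(w^2-2Yw+Y^2)+Xa'Z+\tfrac12Za'Z\Big).$$

*Step 3: the terms containing $Y$.* By stationarity and (6),
$$\mathbb E|\omega^{1/2}y_\tau(t)|^2\le C\|\mathsf C\|_{L^3}^3\sum_{k_0,k}\frac{\omega_k}{(k_0^2+\omega_k^2)^2}\le N^C.\tag{10}$$
So each fixed moment of $\|Y(t)\|_{H^{1/2}}$ and $\|Y(t)\|_{L^4}$ is at most $N^C$.

Recall Young's inequality: $|f_1*\dots*f_n(0)|\le\prod\|f_j\|_{L^{p_j}}$ when $\sum1/p_j\le n-1$. The Wick expansion of $\mathbb E\int{:}X^2{:}Y^2$ is a triangle with double edges. It is therefore bounded by $C\|\mathsf C\|_{L^3}^6$.

The expansion of $\mathbb E\langle{:}X^2{:}Y,\mathsf C({:}X^2{:}Y)\rangle$ consists of connected, loopless, 4-regular graphs on four vertices. In such a graph, opposite edges have equal multiplicity. The three multiplicities are $(3,1,0)$, $(2,2,0)$ or $(2,1,1)$. The first two types are cycles, and AM–GM bounds the third by the second. Each is at most $\|\mathsf C\|_{L^3}^8$. Consequently
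$$\Big|\mathbb E\int_{\mathbb M}{:}X^2{:}\,(Y^2-2Yw)\Big|\le N^C(1+\mathcal L^{1/2}).$$

*Step 4: the other terms of $\mathcal R$.* Work at a fixed time $t$. Let $\mathcal X$ denote any random variable whose fixed moments are each at most $N^C$, uniformly in $t$ and $v$.

Put $A=\gamma^{-2}{:}X^2{:}$. Each Fourier coefficient of ${:}X^2{:}$ has variance at most $CN$. So $A(x)$ and $\partial A(x)$ have variance at most $CN^2$, and
$$\Big|\int{:}X^2{:}\,w^2\Big|=\Big|\int\big(Aw^2+\partial A\cdot\partial(w^2)\big)\Big|\le\mathcal X\|w\|_{L^4}\|w\|_{H^1}.$$

Let $\Pi_j$ average over dyadic squares of side $2^{-j}$. The normalized indicator of such a square has Fourier coefficients bounded by $1$, with square sum $4^j$. Hence $\operatorname{Var}\Pi_jX(x)\le C2^j$, and $\|\Pi_jX\|_{L^\infty}\le2^{j/2}\mathcal X$ for all $j$. Now use
$$\int XZ^3=\int(\Pi_0X)Z^3+\sum_{j\ge1}\int(\Pi_jX)(1-\Pi_{j-1})(Z^3),$$
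which has at most $N+2$ terms, together with
$$\|Z^3(\cdot+h)-Z^3\|_{L^1}\le C|h|^{1/2}\|Z\|_{L^4}^2\|Z\|_{H^{1/2}}.$$
This gives $|\int XZ^3|\le\mathcal X\|Z\|_{L^4}^2\|Z\|_{H^{1/2}}$.

Since $\mathbb E\|X\|_{H^{-1/2}}^2\le CN$, the mass terms are at most $\mathcal X(\|Z\|_{H^{1/2}}+\|Z\|_{L^4}^2)$. Finally,
$$\|w\|_{L^4}\le\|Z\|_{L^4}+\mathcal X,\qquad\|Z\|_{H^{1/2}}\le\mathcal X+C\|w\|_{L^4}^{1/2}\|w\|_{H^1}^{1/2}.$$
So all these terms are bounded by sums of expressions $\mathcal X\|Z\|_{L^4}^\alpha\|w\|_{H^1}^\beta$ with $\alpha/4+\beta/2<1$. Young's inequality for products, integration in $t$ and Step 3 give
$$|\mathbb E\mathcal R|\le\frac{\mathcal L}4+\frac\lambda4\mathbb E\int_{\mathbb M}Z^4+N^C.$$

*Step 5: the weight $G$.* Apply (8) to $-8\log G(X(0))$. As drift, take the extension of $v_\tau(0)$ to $\mathbb M$ with the smallest $\|\cdot\|_{\mathsf C}$ norm. Its squared norm is at most $4|\omega^{1/2}y_\tau(0)|^2+2\|l_\tau\|_{\mathsf C}^2$. By (10),
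$$8\,\mathbb E\log G(X(0)+Z(0))\le\log\mathbb EG(X(0))^8+\mathcal L+N^C.$$
The covariance of $X(0)$ is $\coth(\omega/2)/2\omega$, so its density with respect to $\mu$ is bounded in $L^2(\mu)$. Thus $\mathbb EG(X(0))^8\le C\|G\|_{16}^8$. Inserting Steps 4 and 5 in (9) proves (7). ∎

Let $\mathsf E=\inf\operatorname{spec}\mathsf H$. Taking $G=1$ gives $\mathsf E\ge-N^C$. The trial state $e^{-F}$ in (2), with Lemma 4(1), gives $\mathsf E\le N^C$.

Fix an energy $E\ge N$, and write $\tilde O(\sigma)$ for a quantity bounded by $E^C\sigma$. A **low-energy state** is a unit vector in the spectral subspace $\{\mathsf H-\mathsf E\le E\}$. A vector $u$ with $\|u\|\le1$ is **tame** if
$$G\prec\sigma\quad\Longrightarrow\quad\int|G||u|^2d\mu=\tilde O(\sigma),$$
with an exponent that depends only on the exponent in $\prec$.

**Corollary 6.** Every low-energy state $\psi$ is tame, and $\mathcal E(\psi)=\tilde O(1)$.

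*Proof.* We have $|\psi\rangle\langle\psi|\le e^{E+\mathsf E}e^{-\mathsf H}$. Apply Proposition 5 to $|G|^r$ with $r=E+N^C$. This gives $\int|G||\psi|^2d\mu\le e\|G\|_{16r}$. The bound on $\mathcal E$ follows from (2) and $U\prec1$. ∎

## 5. One renormalization step

Write $R_N=(H_N+1)^{-1}$.

**Proposition 7.** There is a unitary $\mathcal U_N:\mathcal H_N\to\mathcal H_{N+1}$ that acts as the identity on the tensor factor of modes $|k|\le K_1$ and satisfies
$$\|\mathcal U_NR_N\mathcal U_N^*-R_{N+1}\|\le C\varepsilon^\kappa .$$

*Proof.* *Step 1: eliminating high modes.* For $K\in\{K_1,K_2\}$ define the isometry
$$J\chi(\xi,\zeta)=\chi(\xi)\eta_\xi(\zeta).$$
Both $J$ and $J^*$ preserve tameness. This follows from Lemma 4(1) and $|J^*u(\xi)|\le\|u(\xi,\cdot)\|_2$.

Let $u$ be tame with $\mathcal E(u)=\tilde O(1)$. Applying (5) to $u/\eta$ gives
$$\|u-JJ^*u\|\le C(\mathcal E(u)/K)^{1/2}=\tilde O(\delta).\tag{11}$$
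By Cauchy–Schwarz, for $G\prec1$,
$$\int G|u|^2d\mu=\int\langle G\rangle_\xi|J^*u|^2d\mu+\tilde O(\delta).\tag{12}$$

Take $K=K_1$ and $G=U^{>K_2}$. Lemmas 3(2) and 4(3) give $|\nabla\langle G\rangle_\xi|\prec\delta$. By (R3), there is a constant $\mathsf c$, independent of $u$, with $|\mathsf c|\le N^C$ and
$$\int U^{>K_2}|u|^2d\mu=\mathsf c\|u\|^2+\tilde O(\delta).\tag{13}$$

*Step 2: kinetic energy.* From now on $K=K_2$. Put $T=J_1J_0^*$. Let $\psi$ be a low-energy state on lattice $0$, and let $\chi=J_0^*\psi$. By (11), $\|T\psi\|=\|\chi\|=1-\tilde O(\delta)$.

Direct differentiation gives $\mathcal E_1(T\psi)=\frac12\|\nabla\chi+\chi\nabla\bar F_1\|_2^2$. On lattice $0$ it gives
$$\nabla\chi+\chi\nabla\bar F_0=J_0^*(\nabla_\xi\psi+\psi\nabla_\xi F_0)+2\int\psi\,\nabla_\xi\eta_\xi\,d\mu(\zeta).$$
The first term on the right has squared norm at most $2\mathcal E_0(\psi)$. The second is bounded pointwise by $2\Theta(\xi)\|\psi(\xi,\cdot)\|_2$, so its norm is $\tilde O(\delta)$.

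Next, $\bar F_1-\bar F_0=\int_0^1\langle F_1-F_0\rangle_{\xi,\tau}\,d\tau$, where the average is formed with $(1-\tau)F_0+\tau F_1$. Since $F_1-F_0=F_1^{>K_3}-F_0^{>K_3}$, Lemmas 3(2) and 4(3) give $|\nabla\bar F_1-\nabla\bar F_0|\prec\delta$. Hence
$$\mathcal E_1(T\psi)\le\mathcal E_0(\psi)+\tilde O(\delta).$$

*Step 3: potential energy.* Apply (12) and (13) to both $\psi$ and $T\psi$, and use Lemma 3(3). With (2) and Step 2 this gives
$$\langle T\psi,\mathsf H_1T\psi\rangle\le\langle\psi,\mathsf H_0\psi\rangle+\mathsf c_1-\mathsf c_0+\tilde O(\delta).$$
The same holds with the lattices exchanged and $T$ replaced by $T^*$. Applying both inequalities to ground states shows that $\mathsf E_1-\mathsf c_1=\mathsf E_0-\mathsf c_0+\tilde O(\delta)$. Therefore
$$\langle T\psi,H_{N+1}T\psi\rangle\le\langle\psi,H_N\psi\rangle+\tilde O(\delta),\tag{14}$$
and symmetrically.

*Step 4: the unitary.* Split $\xi=(\xi',\xi'')$, where $\xi'$ consists of the modes $|k|\le K_1$. On each lattice, let $\tilde\eta_{\xi''}$ be $\int\eta_\xi\,d\mu(\xi')$, normalized in $L^2$. Since $|\xi'|\prec K_1^{1/2}$, inequality (3) and Lemma 4(2) give
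$$\|\eta_\xi-\tilde\eta_{\xi''}\|_2\prec(K_1/K_2)^{1/2}\le\delta .$$
So the isometries $\tilde J_i$ built from $\tilde\eta$ satisfy $\|(J_i-\tilde J_i)\chi\|=\tilde O(\delta)$ for tame $\chi$.

The operator $\tilde J_1\tilde J_0^*$ has the form $1\otimes T'$, with the identity acting on the variables $\xi'$. The partial isometry $T'$ has infinite-dimensional kernel and cokernel. Extend it to a unitary, and let $\mathcal U_N$ be the resulting operator. By (11), $\mathcal U_N\psi=T\psi+\tilde O(\delta)$ for low-energy $\psi$, and symmetrically for $\mathcal U_N^*$.

*Step 5: resolvents.* For a unit vector $u\in\mathcal H_N$ put $\psi=1_{H_N\le E}R_Nu$. The variational formula for the resolvent and (14) give
$$\begin{aligned}\langle\mathcal U_Nu,R_{N+1}\mathcal U_Nu\rangle&\ge2\operatorname{Re}\langle\mathcal U_Nu,T\psi\rangle-\langle T\psi,(H_{N+1}+1)T\psi\rangle\\&\ge2\operatorname{Re}\langle u,\psi\rangle-\langle\psi,(H_N+1)\psi\rangle-E^C\delta\\&\ge\langle u,R_Nu\rangle-E^{-1}-E^C\delta .\end{aligned}$$
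The reverse inequality follows by symmetry. Choose $E=\delta^{-1/(C+1)}$. ∎

We need three more facts about a single lattice.

**Lemma 8.** Let $\psi$ be a low-energy state of $H_N$.

1. $\|\phi(f)\psi\|+\|\pi(g)\psi\|\le E^C\|(f,g)\|_{H^{1/2}}$.
2. For a fixed trigonometric polynomial $z$, $\|H_N^{1/2}W_N(tz)\psi\|\le C_zE^C(1+t^2)$.
3. If $\|B\|\le1$ and $B$ acts only on the modes $|k|>K_1$, then $\langle\psi,B\psi\rangle=c(B)+\tilde O(\delta)$, with $c(B)$ independent of $\psi$.

*Proof.* *Part 1.* In $L^2(\mu)$ we have $i\pi(g)=(\nabla_g+\nabla_gF)-\nabla_gF-\phi(\omega g)$. The last two terms and $\phi(f)$ are $\prec\|(f,g)\|_{H^{1/2}}$. Apply Corollary 6.

*Part 2.* With $W=W_N(z)$,
$$W^*H_NW+WH_NW^*=2H_N+\int\Big(f^2+|\partial g|^2+(m_N^2+3\lambda\phi^2)g^2+\tfrac\lambda2g^4\Big).$$
Both terms on the left are nonnegative. On the right, $m_N^2+3\lambda\phi^2=3\lambda\,{:}\phi^2{:}+O(N^2)$ and $\int{:}\phi^2{:}\,g^2\prec\|g^2\|_{L^2}$.

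*Part 3.* Take $K=K_1$. By (11), the expectation is $\int|J^*\psi|^2\langle\eta_\xi,B\eta_\xi\rangle\,d\mu+\tilde O(\delta)$. The function $\langle\eta_\xi,B\eta_\xi\rangle$ has gradient at most $C\Theta\prec\delta$. Apply (R3). ∎

## 6. The limit

Use the unitaries $\mathcal U_N$ to identify all $\mathcal H_N$, for large $N$, with one space $\mathcal K$. Then $R_N$ converges to a compact operator $R\ge0$ of norm one, and $\|R_N-R\|\le C\varepsilon^\kappa$. Define
$$\mathcal H=(\ker R)^\perp,\qquad H=R^{-1}-1,$$
and let $I_N$ be the inclusion. On $\mathcal H$,
$$R_N(e^{itH_N}-e^{itH})R=i\int_0^te^{i(t-t')H_N}(R-R_N)e^{it'H}dt'.$$
This gives the bound on the dynamics in (a).

Let $\mathcal D$ be the span of the eigenvectors of $H$. For $\psi\in\mathcal D$ put $\psi_N=1_{H_N\le N}\psi$. If $R\psi=r\psi$ with $r>0$, then $(R_N-r)\psi=O(\varepsilon^\kappa)$. Hence $\|\psi-\psi_N\|\le C_\psi\varepsilon^\kappa$ for all $\psi\in\mathcal D$. Lemma 8 applies to $\psi_N$ with $E=N$.

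### Proof of (b)

For a trigonometric polynomial $z$, the operator $W_N(z)$ on $\mathcal K$ is independent of $N$ once $K_1=K_1(N)$ reaches the largest frequency of $z$. Call it $W(z)$. For $v\in\ker R$ and $\psi\in\mathcal D$, Lemma 8(2) gives
$$|\langle v,W(z)\psi_N\rangle|\le\|R_N^{1/2}v\|\,\|(H_N+1)^{1/2}W(z)\psi_N\|\le C\varepsilon^{\kappa/2}N^C\to0.$$
So $\mathcal H$ reduces every $W(z)$.

Suppose a bounded operator $B$ on $\mathcal H$ commutes with all these $W(z)$. Extend it by zero to $\mathcal K$. For every $N$ it then acts only on the modes $|k|>K_1$ of $\mathcal H_N$. By Lemma 8(3), $\langle\psi,B\psi\rangle$ takes the same value on all unit vectors in $\mathcal D$. So $B$ is a scalar, which proves irreducibility.

The Weyl relations and Lemma 8(1) give, for $\psi\in\mathcal D$ and lattice functions $z,z'$,
$$\|(W_N(z)-W_N(z'))\psi\|\le C_\psi\big(\varepsilon^\kappa+(N^C+\|z\|_{L^2})\|z-z'\|_{H^{1/2}}\big).\tag{15}$$
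For $z\in H^s$, let $z^{(N)}$ be its truncation to $|k|\le K_1(N)$. Then $\|z-z^{(N)}\|_{H^{1/2}}\le K_1^{1/2-s}\|z\|_{H^s}$.

By (15), the increments of $W(z^{(N)})\psi$ are summable, uniformly on bounded subsets of $H^s$. The strong limits $W(z)$ therefore form a strongly continuous Weyl representation. If lattice functions $z_N$ tend to $z$ in $H^s$, compare $z_N$ with $z_N^{(N)}$ using (15). This gives $W_N(z_N)\to W(z)$ strongly on $\mathcal H$, and proves (b).

### Uniqueness of the ground state

**Lemma 9.** A bounded operator $B$ on $\mathcal H$ that commutes with $R$ and with all $e^{i\phi(f)}$ is a scalar.

*Proof.* We may take $B=B^*$ with $\|B\|\le1$, extended by zero to $\mathcal K$. Fix a real trigonometric polynomial $g$ with $\|g\|_{L^2}=1$. Put $\pi=\pi(g)$, $\rho=R_N^{1/2}$ and $Q=\rho\pi\rho$. Then $\|[B,\rho]\|\le C\varepsilon^{\kappa/2}$.

For all real $t$,
$$e^{-it\phi(g)}H_Ne^{it\phi(g)}=H_N+t\pi+t^2/2\ge0 .$$
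Taking $t=\pm1$ gives $\|Q\|\le1$. Taking $t=\pm\sqrt E$ gives $\|1_{H_N>E}\,Q\,1_{H_N>E}\|\le2E^{-1/2}$.

The same identity gives $e^{-it\phi(g)}R_Ne^{it\phi(g)}=R_N-t\rho Q\rho+O(t^2)$. The left side commutes with $B$ up to $C\varepsilon^\kappa$. Choosing $t=\varepsilon^{\kappa/2}$ yields $\|[B,\rho Q\rho]\|\le C\varepsilon^{\kappa/2}$.

By Lemma 8(1), $\|1_{H_N>E'}\,Q\,1_{H_N\le E}\|\le E^C/\sqrt{E'}$. Take $E'=E^{2C+1}$ and $\tau=1/E'$. Then $\|1_{H_N>E'}Q\|\le3E^{-1/2}$, and so
$$\|Q-(\rho+\tau)^{-1}\rho Q\rho(\rho+\tau)^{-1}\|\le CE^{-1/2}.$$
It follows that $\|[B,Q]\|\le CE^{-1/2}+C\tau^{-3}\varepsilon^{\kappa/2}$. With $E$ a small power of $1/\varepsilon$, this is $O(\varepsilon^c)$ for some $c>0$.

Now let $\psi\in\mathcal D$, $u=e^{it\pi}\psi_N$ and $u'=\rho^{-1}u$. By Lemma 8, $\|u'\|+\|\pi u\|\le CN^C$, locally uniformly in $t$. Hence
$$\Big|\frac d{dt}\langle u,Bu\rangle\Big|=2|\operatorname{Im}\langle\pi u,Bu\rangle|\le|\langle u',[Q,B]u'\rangle|+CN^C\varepsilon^{\kappa/2}\to0 .$$
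So $B$ commutes with $e^{it\pi(g)}$. By irreducibility, $B$ is a scalar. ∎

Since $R$ is compact with norm one, $\ker H\ne0$. Suppose $\dim\ker H\ge2$. Then the first excited eigenvalue $\Delta_N$ of $H_N$ tends to zero. Let $\Psi_N$ be a real normalized eigenvector for it. Along a subsequence, $\Omega_N$ and $\Psi_N$ converge to orthonormal vectors $\Omega,\Psi\in\ker H$.

Let $\phi_t$ be the stationary ground-state Markov process of $H_N$, and let $G=\Psi_N/\Omega_N$. Then $\mathbb E|G(\phi_t)-G(\phi_0)|^2\le2t\Delta_N$. Consider a word
$$A_N=e^{i\phi(f_0)}e^{-t_1H_N}e^{i\phi(f_1)}\cdots e^{-t_nH_N}e^{i\phi(f_n)},\qquad t=\textstyle\sum t_j,$$
with trigonometric polynomials $f_j$. The Feynman–Kac formula gives
$$|\langle\Psi_N,A_N\Omega_N\rangle-\langle\Omega_N,A_N\Psi_N\rangle|\le\mathbb E|G(\phi_0)-G(\phi_t)|\to0 .$$
So $\langle\Psi,A\Omega\rangle=\langle\Omega,A\Psi\rangle$ for all limit words $A$. By Lemma 9 and the bicommutant theorem, their span is weakly dense in $B(\mathcal H)$. But the identity fails for $A=|\Psi\rangle\langle\Omega|$, a contradiction.

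Thus $\ker H=\mathbb C\Omega$. Norm convergence of the resolvents gives $\|\Omega_N-I_N\Omega\|\le C\varepsilon^\kappa$, after adjusting the phase of $I_N$. This completes (a).

### Proof of (c) and Corollary 2

Let $z_y$ be the translate of $z$ by $y$. For dyadic $y$, lattice symmetry together with (a) and (b) shows that $\langle W(z_y)\Omega,e^{itH}W(z'_y)\Omega\rangle$ does not depend on $y$. By continuity this holds for all $y$. Since $\Omega$ is cyclic, the maps $W(z)\Omega\mapsto W(z_y)\Omega$ define the group in (c).

For the corollary, we use two standard facts [19]: $\mathsf s\in H^s$ for some $s>1/2$, and $|\hat{\mathsf s}|\ge c$ on $[-\pi,\pi]^2$. The scaling equation gives $\alpha^n_N(W_n(z))=W_N(z_N)$, where
$$\hat z_N(k)=\hat z(k)\,\hat{\mathsf s}(2^{-n}k)/\hat{\mathsf s}(2^{-N}k)$$
and $\hat z$ is extended periodically. By dominated convergence, $z_N$ converges in $H^s$ to the function with coefficients $\hat z(k)\hat{\mathsf s}(2^{-n}k)$. The correlation functions then converge by (a) and (b).

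The closed span in $H^s$ of these limit functions is invariant under dyadic translations, hence under all translations. For each $k$ some $\hat{\mathsf s}(2^{-n}k)$ is nonzero, so the span is all of $H^s$. The limit state is therefore pure by (b), and not quasi-free by (e), which is proved in Section 8.

## 7. Causality

By continuity and symmetry, it suffices to treat smooth $z,z'$ and a time $T>0$. Choose $\theta>0$ with $(1+2\theta)T<\operatorname{dist}(\operatorname{supp}z,\operatorname{supp}z')$. On $\Lambda_N$ use the restrictions of $z$ and $z'$. These converge in $H^s$.

**Truncating the potential.** Let $v(u)=\frac12(m_N^2-1)u^2+\frac\lambda4u^4$ and $b=\varepsilon^{-3/5}$. Put $\tilde v(u)=v(u)\chi(u/b)$, where $\chi\in C_c^\infty$ equals one on $[-1,1]$. Let $\tilde H_N$ be $H_N$ with $v$ replaced by $\tilde v$.

Since $|m_N^2|\le Cb^2$ and $\phi(x)\prec\varepsilon^{-1/2}$,
$$|H_N-\tilde H_N|\le Cb^4\int|\phi/b|^{40}\prec\varepsilon .$$
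Duhamel's formula and tameness of the normalized vectors $e^{itH_N}\psi_N$ show that $e^{it\tilde H_N}\to e^{itH}$ strongly on $\mathcal H$. So we may use the dynamics of $\tilde H_N$.

Writing $\tilde v'$ as a Fourier integral gives, for a field operator $A$ and a Weyl operator $B$,
$$\|[\tilde v'(A),B]\|\le Cb^2\|[A,B]\|.\tag{16}$$
All commutators are taken on the form domain of $\tilde H_N$. This domain is invariant under the dynamics and the Weyl operators.

**The free kernel.** Let $D_t$ be the kernel of $\gamma^{-1}\sin t\gamma$. For $0\le t\le T$ and $j\le2$,
$$|\partial_t^jD_t(x)|\le C\varepsilon^{-4}\exp\Big(-\frac c\varepsilon\big(|x|-(1+\theta)t\big)_+\Big).\tag{17}$$
To see this, write the kernel on $\varepsilon\mathbb Z^2$ as a Fourier integral and shift $k$ by $icx/(\varepsilon|x|)$. The integrand is entire in $\gamma^2$. For small $c=c(\theta)$,
$$|\operatorname{Im}\gamma_k|\le|\operatorname{Im}\hat k|\le(1+\theta)|\operatorname{Im}k|,\qquad\hat k_j=2\varepsilon^{-1}\sin(\varepsilon k_j/2).$$
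Periodizing, and using the trivial bound inside the cone, gives (17).

Put $\beta=\varepsilon^{-7/10}$. On $|x|\le(1+\theta)t+1/\beta$, use Cauchy–Schwarz and $\|D_t\|_{L^2}^2\le CN$. Outside this set, use (17). The result is
$$\int e^{\beta|x|}|D_t|\le C\sqrt N\,(t+\beta^{-1})e^{\beta(1+\theta)t},\qquad\int e^{\beta|x|}|\partial_t^jD_t|\le C\varepsilon^{-4}e^{\beta(1+\theta)t}.\tag{18}$$

**The Lieb–Robinson bound.** The Heisenberg field of $\tilde H_N$ satisfies
$$\phi(t)=\partial_tD_t*\phi+D_t*\pi-\int_0^tD_{t-t'}*\tilde v'(\phi(t'))\,dt'.\tag{19}$$
Let $B=W_N(z')$ and $d(x)=\operatorname{dist}(x,\operatorname{supp}z')$. Define
$$\mathcal S=\sup_{x,\ 0\le t\le T}e^{\beta(d(x)-(1+2\theta)t)}\|[\phi(t,x),B]\|.$$
This is finite because $\tilde v'$ is bounded. Equations (16), (18) and (19) give
$$\mathcal S\le C\varepsilon^{-4}+Cb^2\sqrt N\,\mathcal S\int_0^\infty(t+\beta^{-1})e^{-\theta\beta t}dt\le C\varepsilon^{-4}+C\sqrt N\,\varepsilon^{1/5}\mathcal S .$$
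So $\mathcal S\le C\varepsilon^{-4}$ for large $N$.

Differentiating (19) gives the same weighted bound for $[\pi(t,x),B]$, with $\varepsilon^{-C}$ in place of $\varepsilon^{-4}$. Therefore
$$\|[e^{iT\tilde H_N}W_N(z)e^{-iT\tilde H_N},W_N(z')]\|\le\varepsilon^{-C}e^{-c\beta}\to0 .$$
Passing to the strong limit on $\mathcal H$ proves (d).

## 8. The limit is interacting

Work on $\Lambda_N$. Let $P=P_N$ be the part of the sum defining $F$ in which one momentum satisfies $K_1/2<|k|\le K_1$ and the other three satisfy $K_1/8<|k|\le K_1/2$. There are $\asymp K_1^6$ such quadruples, and each contributes $\asymp K_1^{-6}$ to the variance. Hence
$$\sigma^2:=\|P\|_2^2=\mu(PF)\asymp1 .$$

Put $\mathcal G(P,Q)=\nabla P\cdot(2\omega)^{-1}\nabla Q$. Both $\mathcal G(P,P)$ and $\mathcal G(P,F)$ have mean $4\sigma^2$. Their other Wick kernels lie between $0$ and $CK_1^{-1}u_n$. By the proof of Lemma 3, both differ from $4\sigma^2$ by a term $\prec K_1^{-1}$. Also $|\omega^{-1}\nabla P|\prec K_1^{-1/2}$.

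Since $P$ lies in the fourth Wiener chaos, $\mu(PG)=\frac14\mu(\mathcal G(P,G))$. Take $G=e^{itP}\Omega_N^2$:
$$\int Pe^{itP}\Omega_N^2\,d\mu=\frac14\int e^{itP}\Big[\big(it\,\mathcal G(P,P)-2\mathcal G(P,F)\big)\Omega_N^2+\Omega_N\,\omega^{-1}\nabla P\cdot(\nabla\Omega_N+\Omega_N\nabla F)\Big]d\mu .$$
Let $h(t)=\int e^{itP}\Omega_N^2\,d\mu$. By Corollary 6 with $E=N$, we get $h'=-(t+2i)\sigma^2h+o(1)$, locally uniformly in $t$. Thus
$$h(t)=e^{-t^2\sigma^2/2-2it\sigma^2}+o(1).$$
Fix a small $t>0$. Then $\langle\Omega_N,\sin(tP_N)\Omega_N\rangle\le-c<0$ for all large $N$. Since $P_N$ depends only on modes $|k|\le K_1$, parts (a) and (b) give
$$\limsup_N\,\langle\Omega,\sin(tP_N)\Omega\rangle\le-c.\tag{20}$$

Under a translation-invariant Gaussian law, distinct pairs of modes $\{\pm k\}$ are independent, and the nonzero modes are centred. Changing the sign of all modes with $|k|>K_1/2$ preserves the law and changes the sign of $P_N$. So $\sin(tP_N)$ has mean zero. It is also eventually independent of any fixed finite set of modes.

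Any probability density can be approximated in $L^1$ by functions of finitely many modes. Hence the integral of $\sin(tP_N)$ against any such density tends to zero. By (20), the law of $\phi$ in $\Omega$ has no such density. This proves (e) and completes the proof of Theorem 1. ∎
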